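\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}

\renewcommand\ge{\geqslant}\renewcommand\le{\leqslant}
\def\Re{\operatorname{Re}}\def\Im{\operatorname{Im}}
\def\poly{\operatorname{poly}}\def\dist{\operatorname{dist}}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\Q{\mathbb Q}
\def\fA{\mathfrak A}\def\fB{\mathfrak B}
\def\bK{\mathbf K}\def\bL{\mathbf L}\def\cU{\mathcal U}
\def\e{\varepsilon}\def\w{\omega}\def\dd{\mathrm d}
\def\cut#1{\langle #1\rangle}
\def\alg{\mathrm{alg}}\def\trans{\mathrm{trans}}

\begin{document}

\title{Wilkie's conjecture for the restricted Riemann zeta function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wilkie's conjecture for the real field expanded by the Riemann zeta function, restricted to compact subsets of the half-plane $\Re s>1/2$. The transcendental part of a definable set contains at most $\poly(g,\log H)$ points of degree $g$ and height $H$. The proof goes through two further results: a polynomial B\'ezout bound for systems of equations in $\zeta$ and its derivatives, and an Ax--Schanuel theorem for $\zeta$ at any number of arguments.
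\end{abstract}
\maketitle

\section{Introduction}

\subsection{Statement of the main results}
Put $Z(s):=(s-1)\zeta(s)$, an entire function. Let $\R_\zeta$ be the expansion of $(\R,<,+,\cdot)$ by all real constants and by the restrictions of $\Re Z$ and $\Im Z$ to the closed rectangles in the half-plane $\Re s>1/2$.

For $A\subset\R^m$, let $A^\trans$ be what remains of $A$ after all its connected semialgebraic subsets of positive dimension are removed. Write $A(g,H)$ for the set of $p\in A$ with $[\Q(p):\Q]\le g$ whose coordinates have absolute multiplicative height at most $H$.

\begin{Thm}\label{thm:wilkie}
For every $\R_\zeta$-definable set $A\subset\R^m$ there are constants $C,\kappa$ such that
\[ \#A^\trans(g,H)\le C\,(g\log H)^\kappa\qquad(g\ge1,\ H\ge3). \]
\end{Thm}

In the Pfaffian setting such estimates rest on Khovanskii's bounds. The zeta function satisfies no algebraic differential equation, and we need the following substitute.

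\begin{Thm}\label{thm:bezout}
Let $E\subset\C$ be compact with $E\cap(1-E)=\emptyset$, let $E'\subset\C^l$ be compact, and fix $n,r$. There are constants $C,\kappa$ such that every system of complex polynomial equations of degree at most $d$ in
\[ x_1,\dots,x_n,\quad u_1,\dots,u_l,\quad Z^{(k)}(x_i)\quad(i\le n,\ k\le r) \]
has at most $Cd^\kappa$ isolated solutions $(x,u)\in E^n\times E'$.
\end{Thm}

Theorem~\ref{thm:bezout} is proved together with a quantitative form of the following Ax--Schanuel theorem.

\begin{Thm}\label{thm:ax}
Let $x_1,\dots,x_n$ be nonconstant holomorphic germs in one variable, with $x_i\ne x_j$ and $x_i\ne1-x_j$ for $i\ne j$. Then for every $r\ge0$,
\[ \operatorname{trdeg}_\C\C\big(x_i,\zeta^{(k)}(x_i):i\le n,\ k\le r\big)\ge n(r+1)+1. \]
\end{Thm}

Our constants are ineffective, and Theorems~\ref{thm:wilkie} and~\ref{thm:bezout} do not cover the critical line; see \S\ref{sec:concluding}.

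\subsection{Background}
Pila and Wilkie \cite{PW} proved the bound $O(H^\e)$ for rational points in every o-minimal structure, and Wilkie conjectured a polylogarithmic bound for $\R_{\exp}$. Binyamini and Novikov \cite{BN} obtained such a bound for the restricted exponential and sine. Binyamini, Novikov and Zak \cite{BNZ} settled the cases of $\R_{\exp}$ and of restricted Pfaffian functions. Extensions to classes of sharply o-minimal structures appear in \cite{BNZ,BCN}; in those structures polynomial B\'ezout bounds are part of the axioms. The effective bounds of \cite{LN} go beyond the Pfaffian class, but still require differential equations.

For $\zeta$, the counting results known to us concern curves. Masser \cite{Masser} proved a polylogarithmic bound for the graph of $\zeta$ over $(2,3)$; see also \cite{BJ}, and \cite{Besson} for $\Gamma$. Coman and Poletsky \cite{CP} proved a polynomial bound for the zeros of $P(s,\zeta(s))$. On the functional side, the differential transcendence of $\zeta$ goes back to Hilbert and Ostrowski \cite{Ost}, and translates of $\zeta$ and $\Gamma$ are treated in \cite{MMY}. For recent work on $\Gamma$ see \cite{DVP,EPZ}. In Theorem~\ref{thm:ax} the arguments are arbitrary, and may themselves be defined implicitly through $\zeta$.

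\subsection{Overview of the proof}
Theorem~\ref{thm:wilkie} follows from Theorem~\ref{thm:bezout} by the method of Weierstrass polydiscs of \cite{BN}. Replacing $Z$ by a Taylor polynomial would prove Theorem~\ref{thm:bezout}, unless the system is extremely close to having a curve of solutions. We must therefore exclude \emph{approximate} violations of Theorem~\ref{thm:ax}. As in Ax's work \cite{Ax}, a violation is a linear relation between the forms $\dd Z^{(k)}(x_i)-Z^{(k+1)}(x_i)\,\dd x_i$.

Using harmonic measure, we continue such a relation along its curve until some $|\Re x_i|$ is large. There the Euler product supplies many independent exponentials $p^{-x_i}$, and no relation can accommodate them all.

Some arguments may move to the left, and then the functional equation brings in $\Gamma$. The induction must therefore include the trigamma function at large arguments. A relation may then force one of these arguments to circle the origin. In that case we get a contradiction from the Stokes jumps of Stirling's series. The use of Stokes phenomena to prove independence is familiar from \cite{RSS}.

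Finally, the arguments may be almost constant. To handle this we prove the independence theorem and the B\'ezout bound by a joint induction.

\subsection{Contents of this paper}
Weierstrass polydiscs are treated in \S\ref{sec:W}. In \S\ref{sec:approx} we set up a calculus of approximate algebraic relations, and in \S\ref{sec:exp} we apply it to exponentials. The independence theorem is stated in \S\ref{sec:config}, where the Euler product is used. Continuation and the Stokes argument occupy \S\ref{sec:cont}. The induction is completed in \S\ref{sec:zeros}, and the main theorems are deduced in \S\ref{sec:main}.

\section{Weierstrass polydiscs and interpolation}\label{sec:W}

We often use the following estimate \cite[Ch.~5]{Hayman}. If $f$ is holomorphic and zero-free in a disc of radius $\rho$, and takes each value at most $p$ times, then at the center
\begin{equation}\label{eq:H}
|f'/f|\le4p/\rho.
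\end{equation}

Let $X$ be an analytic subset of pure dimension $k<n$ of the unit ball in $\C^n$, of volume at most $v$, where $v\ge2$. Following \cite{BN}, a polydisc $\Delta=\Delta_z\times\Delta_w$ in unitary coordinates is a \emph{Weierstrass polydisc} for $X$ if $\dim\Delta_z=k$ and $X$ misses $\bar\Delta_z\times\partial\Delta_w$. Then $X\cap\Delta\to\Delta_z$ is a finite branched cover. The next lemma is the construction of \cite{BN}, with volume in place of Pfaffian complexity.

\begin{Lem}\label{lem:W}
There is a Weierstrass polydisc centered at $0$, with radii between $v^{-C}$ and $1/(4n)$ and covering degree at most $v^C$, such that $\dist(X,\bar\Delta_z\times\partial\Delta_w)\ge v^{-C}$. Here $C=C(n)$.
\end{Lem}
\begin{proof}
By Lelong's lower bound for volumes, $O(v\delta^{-2k})$ balls of radius $\delta$ cover the part of $X$ in the ball of radius $1/2$. Hence $O(v\delta^{-2k-1})$ such balls cover its orbit under the unit scalars. Since $2k+1<2n$, the orbit misses a ball of radius $\gg1/v$ whose center has norm between $1/(8n)$ and $1/(4n)$. Take the line through this center as a fiber direction. We get a polydisc in which $X$ projects properly to a hyperplane, with a gap $\gg1/v$. The image has volume at most $v$, and we repeat $n-k$ times. Finally, the degree times the volume of $\Delta_z$ is at most $v$.
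\end{proof}

\begin{Prop}\label{prop:interp}
Fix an affine map $f:\C^n\to\C^{k+1}$. There is a nonzero integer polynomial of degree $\poly(v,g,\log H)$ vanishing at all points $f(p)$ of degree at most $g$ and height at most $H$, for $p\in X$ with $|p|\le1/2$.
\end{Prop}
\begin{proof}
Cover the ball of radius $1/2$ by $\poly(v)$ halved Weierstrass polydiscs, and consider one of them, of covering degree $e$. We use the Weierstrass interpolation of \cite[\S2]{BN}: a function $F$ holomorphic near the tripled polydisc agrees on $X\cap\Delta$ with a series $\sum c_{\alpha\beta}z^\alpha w^\beta$, with all $\beta_i<e$, whose terms are bounded on $\Delta$ by $3^n\sup|F|$.

We apply the box principle, as in \cite{Hab,BNZ}. Consider integer polynomials $P$ of degree at most $D$ in each variable, with coefficients at most $H^D$. Put $T=CgD\log H$ with $C$ large. If $D^{k+2}\log H\gg e^nT^{k+1}$, then for some $P\ne0$ all terms of $P\circ f$ with $|\alpha|<T$ are at most $2^{-T}$. This condition holds for some $D=\poly(e,g,\log H)$. Then $|P\circ f|\le2^{-T/2}$ on the part of $X$ in the halved polydisc. By Liouville's inequality $P$ vanishes at the points in question. Now multiply the polynomials for all the polydiscs.
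\end{proof}

\section{Approximate algebraic relations}\label{sec:approx}

\subsection{Cuts, levels and the generic point}
Until the end of \S\ref{sec:zeros} we work in an $\aleph_1$-saturated nonstandard extension. Numbers, functions and polynomials are internal. Numbers of variables and orders of derivatives are always standard.

For infinite $d$, the \emph{cut} $\cut d$ is the set of nonnegative numbers bounded by a standard power of $d$. Fix a cut $\fB=\cut d$. \emph{The letter $\Lambda$ denotes an element of $\fB$, which may change at each occurrence.} Unless stated otherwise, polynomials, varieties and algebraic functions have degree at most $\Lambda$. The norm of a polynomial is the largest modulus of a coefficient.

A \emph{level} is a proper initial segment $\fA\ni1$ of the nonnegative numbers with $\fB\fA=\fA$. We write $a\succ\fA$ if $a$ exceeds all elements of $\fA$. Given finitely many $a_i\succ\fB$, there is $\nu\succ\fB$ with $\log\nu\in\fB$ and all $a_i\succ\cut\nu$. We refer to this as choosing $\nu\succ\fB$ \emph{small enough}.

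Call a measurable subset of $\{|\tau|<1/2\}$ \emph{thin} if its area is less than $1/\Lambda$ for all $\Lambda$. Fix an ultrafilter of internal sets that contains no thin set. Statements about functions of $\tau$ are understood to hold on a set in this ultrafilter. At level $\fA$, a function $g$ is \emph{bounded} if $|g|\le e^a$ for some $a\in\fA$. It is \emph{negligible}, written $g\equiv0$, if $|g|\le e^{-a}$ for every $a\in\fA$. Bounded functions modulo negligible ones form a field, the \emph{residue field}.

For a holomorphic function $g$ on the unit disc, ``bounded'' will mean $\sup|g|\le e^a$ with $a\in\fA$. If such a function satisfies $|g|\le e^{-s}$ on a subset of $\{|\tau|<1/2\}$ of area at least $e^{-\sqrt d}$, then by the Remez inequality
\begin{equation}\label{eq:remez}
\sup_{|\tau|\le3/4}|g|\le e^{a-s/d}.
\end{equation}
In particular, if $g$ is negligible then it is uniformly so.

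\subsection{Differentials}
A \emph{Nash germ} at a bounded tuple $g$ is a choice, for each $\tau$, of a branch $\phi$ of a fixed (possibly reducible) algebraic function. We require that, for a fixed $a\in\fA$, the branch is holomorphic and bounded by $e^a$ on the polydisc of radius $e^{-a}$ about $g(\tau)$. Nash germs are closed under composition and differentiation. The \emph{closure} of a family of bounded functions is the set of residues of all $\phi(g)$, with $g$ a finite subfamily. A bounded tuple $y$ is \emph{free} if $P(y)\not\equiv0$ for all polynomials $P$ of norm $1$.

\begin{Lem}\label{lem:nash}
Let $y$ be free.
\begin{enumerate}
\item Each branch $\phi\ne0$ of an algebraic function is holomorphic and zero-free on a polydisc of non-negligible radius about $y$. Its logarithmic derivatives are Nash germs. Thus $\phi$ is a Nash germ if $\phi(y)$ is bounded, and its derivatives at $y$ are negligible if $\phi(y)$ is.
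\item If $g$ is bounded and $(y,g)$ is not free, then $g\equiv\phi(y)$ for a Nash germ $\phi$.
\end{enumerate}
\end{Lem}
\begin{proof}
(1) Take the product of the discriminant and the two extreme coefficients of the minimal polynomial, and scale it to norm $1$. It is non-negligible at $y$, so it has no zeros on such a polydisc. Apply \eqref{eq:H} on lines.

(2) Let $P(y,g)\equiv0$ with $P$ of norm $1$, and write $P(y,T)=\sum c_i(T-g)^i$. Then $c_0\equiv0$, while some $c_i\not\equiv0$. Hence there is a root within $\Lambda|c_0/c_i|^{1/i}\equiv0$ of $g$. Apply (1).
\end{proof}

Let $\Omega_\fA$ be the vector space over the residue field generated by symbols $\dd g$, for $g$ in that field, subject to the chain rule for all Nash germs. Extend a free tuple to a maximal family $y$ whose finite subfamilies are free. By Lemma~\ref{lem:nash}, every residue has the form $\phi(y)$ and has well-defined partial derivatives in the $y_i$. So the $\dd y_i$ form a basis of $\Omega_\fA$. Consequently:
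\begin{itemize}
\item a tuple is free if and only if its differentials are independent;
\item $g$ lies in the closure of a family if and only if $\dd g$ lies in the span of its differentials.
\end{itemize}
The dimension of this span is the \emph{rank} of the family. A bounded function taking at most $\Lambda$ values has zero differential.

\begin{Lem}\label{lem:reduce}
Let $\fA'\subset\fA$ be levels, and let $a_i,g_i$ be bounded at level $\fA'$. If $\sum a_i\,\dd g_i$ vanishes in $\Omega_\fA$, then it vanishes in $\Omega_{\fA'}$.
\end{Lem}
\begin{proof}
Choose a maximal $\fA$-free subtuple $y$ of $(a,g)$. After negligible changes, the $a_i$ and $g_i$ are Nash germs in $y$. Then $\sum a_i\,\dd g_i-\sum e_j\,\dd y_j$ vanishes identically, for certain germs $e_j$ that are negligible at $y$. It therefore suffices to prove the following at level $\fA'$: if a bounded point $p$ lies on a variety $W$, and a standard polynomial $1$-form $\alpha$ vanishes on $W$, then $\alpha(p)=0$ in $\Omega_{\fA'}$.

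We may assume that $W$ has pure dimension $k$, and we use induction on $k$. If $p$ has rank $k$, then by Lemma~\ref{lem:nash}(1) it lies on the graph of a Nash map contained in $W$. The chain rule then applies.

Otherwise, apply Lemma~\ref{lem:W} to $W$ around $p$. Because of the gap, the projection $\pi$ to the base can be taken from a fixed set of $\Lambda$ linear maps. So $\pi(p)$ has rank less than $k$, and it lies at negligible distance from a fixed hypersurface $\{P=0\}$. The cover has degree at most $\Lambda$, so its fibers vary H\"older continuously with exponent $1/\Lambda$. Hence there is $p'\equiv p$ in $W$ with $P(\pi(p'))=0$. Taking the union over all $\pi$, we see that $p'$ lies on a subvariety of $W$ of smaller dimension. The form $\alpha$ vanishes on this subvariety too, and induction applies.
\end{proof}

\subsection{The derivation}
Let $\bK$ be the closure of the bounded holomorphic functions on the unit disc.

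\begin{Lem}\label{lem:der}
Differentiation in $\tau$ induces a derivation $\partial$ of $\bK$ satisfying the chain rule. If $\fA=\fB$ and $\partial a=0$, then $\dd a=0$.
\end{Lem}
\begin{proof}
Suppose $\phi(g)\equiv0$, with $g$ holomorphic. Cut the disc into squares of non-negligible size, so small that the branches $\phi\circ g$ are holomorphic and bounded on the tenfold squares. At most $\Lambda$ branches occur on each square. Fix $s\in\fA$ and consider the set where $|\phi(g)|\le e^{-s}$. Discard those $\tau$ whose branch is used on a portion of this set of relative area less than $e^{-\sqrt d/2}$ in their square. The discarded set is thin. At the remaining points, \eqref{eq:remez} and Cauchy's estimate bound the derivative by $e^{a_0-s/d}$, with $a_0\in\fA$ independent of $s$. So the derivative is negligible, and $\partial$ is well defined.

Now let $\fA=\fB$ and $\partial a=0$. Write $P(y,a)=0$ with $y$ free and holomorphic and $P$ of norm $1$. By the same argument, $a$ is congruent to the number $a(\tau)$ on a disc of radius $e^{-\Lambda}$ about $\tau$. By the three circles theorem, $P(y(\cdot),a(\tau))$ is uniformly negligible. Thus $a(\tau)$ is congruent to one of the roots of a fixed non-negligible polynomial $P(y(\tau_0),T)$.
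\end{proof}

The Lie derivative makes the $\bK$-span of $\dd\bK$ a module over the Ore domain $\bK[\partial]$. If $z(\tau)$ is a tuple of holomorphic functions and $H$ is holomorphic, put
\[ \w[H]:=\dd\big(H(z)\big)-\sum_i\frac{\partial H}{\partial z_i}(z)\,\dd z_i. \]
This is a derivation in $H$, and it vanishes on Nash germs. If $D$ is a derivation satisfying the chain rule and killing all $\w[f^{(k)}(z_i)]$, for instance $\partial$, then its Lie derivative satisfies
\begin{equation}\label{eq:lie}
L_D\,\w[f^{(k)}(z_i)]=Dz_i\cdot\w[f^{(k+1)}(z_i)].
\end{equation}
The form $\eta[v]:=\w[e^v]/e^v$ is killed by $L_\partial$.

\section{Exponentials}\label{sec:exp}

In this section we consider holomorphic functions $v$ on the unit disc with $v(0)=0$ and $|v|\le\Lambda$. We call a finite family of them \emph{$\Z$-independent} if no nontrivial combination with integer coefficients of size at most $\Lambda$ is negligible. The first lemma is an approximate form of the residue argument of \cite{Ax}.

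\begin{Lem}\label{lem:ax}
If $v_1,\dots,v_s$ are $\Z$-independent, then the forms $\eta[v_i]$ are linearly independent.
\end{Lem}
\begin{proof}
Take a shortest relation $\sum c_i\eta[v_i]=0$, with one coefficient equal to $1$. Applying $L_\partial$ gives $\partial c_i=0$. Express $c_i$, $v_i$ and $X_i=e^{v_i}$ as Nash germs in a free tuple $y$ extending a maximal free subtuple of $c$. Then
\[ \alpha:=\sum c_i(\dd\log X_i-\dd v_i)=\sum\alpha_j\,\dd y_j,\qquad\alpha_j(y)\equiv0. \]
Restrict to the line $\sigma\mapsto y+\sigma\,\partial y$. We choose the representatives of $\partial y$ so that the $c_i$ are constant on it. Our germs become functions on a cover of degree at most $\Lambda$ of the $\sigma$-sphere. Their zeros, poles and branch points lie over a set $\Sigma\ni\infty$ of at most $\Lambda$ points, at non-negligible distance from $0$. By \eqref{eq:H} their logarithmic derivatives are at most $\Lambda/\dist(\sigma,\Sigma)$.

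Let $\kappa>0$ be negligible. By the pigeonhole principle there is $\rho\in[\kappa^\Lambda,\kappa^3]$ such that no spherical distance between points of $\Sigma$ lies in $[\kappa\rho,\rho/\kappa]$. Surround the resulting clusters by discs of radius $\rho$. Let $V$ be the component, containing the base point, of the part of the cover lying over the complement of these discs. On $V$ the $\log|\alpha_j|$ vary by at most $\Lambda\log(1/\rho)$. So for a suitable $\kappa$ the periods of $\alpha$ over the boundary circles of $V$ are negligible.

These periods are $2\pi i\sum c_im_i$, where $m_i$ is the winding number of $X_i$ and $|m_i|\le\Lambda$. Hence the vectors $m$ do not span $\Q^s$. Choose an integer vector $q\ne0$ of size at most $\Lambda$ orthogonal to all of them, and put $Y=\prod X_i^{q_i}$.

Each boundary circle is the middle of a collar of modulus at least $\log(1/\kappa)/\Lambda$. On this collar $\log Y$ is single-valued, with derivative at most $\Lambda$ in the cylindrical metric. By the Laurent expansion, this derivative is negligible on the circle itself. So $\log|Y|$ has zero flux and negligible oscillation on each boundary circle. By Green's formula its Dirichlet integral over $V$ is negligible, and hence so is its gradient at the base point.

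Thus $\sum q_iv_i'(\tau)\equiv0$. The vector $q$ depends on $\tau$ but takes at most $\Lambda$ values. So \eqref{eq:remez} contradicts $\Z$-independence.
\end{proof}

The second lemma is an approximate case of Waldschmidt's linear subgroup theorem \cite{Wal}. We include the usual proof by Schneider's method.

\begin{Lem}\label{lem:primes}
Let $u_1,\dots,u_t$ be $\Z$-independent. For any standard finite set of primes $p$, the family $\{u_a\log p\}$ becomes $\Z$-independent after deleting at most $C(t)$ members.
\end{Lem}
\begin{proof}
A relation $\sum q_{ap}u_a\log p\equiv0$ gives a \emph{relation vector} $z=(\sum_pq_{ap}\log p)_a$. The point $e^z$ is rational, of height at most $e^\Lambda$. Put $s_0=1$ and $s_h=(h^2+1)s_{h-1}$. Suppose there are $s_t$ relation vectors that are linearly independent over $\Q$.

Among rational subspaces of height at most $\Lambda$ that contain $s_h$ independent relation vectors, where $h$ is the dimension of the subspace, choose one, $V$, with $h$ minimal. Then $h\ge1$. Identify $V\otimes\C$ with $\C^h$ by a coordinate projection, and call the vectors $z_j$. By $\Z$-independence, for some $\tau_0$ the linear form $z\mapsto\sum z_au_a(\tau_0)$ is non-negligible on $V$. So the $z_j$ lie at negligible distance from a hyperplane of $\C^h$.

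Let $|z_j|\le\Lambda_0$ with $1\le\Lambda_0\in\fB$. Take $M\in\fB$ large, and set $D=M^{h-1/2}$ and $T=C\Lambda_0DM$ with $C$ large and standard. Then $D^{h+1}M\gg T^h$. The box principle gives a nonzero integer polynomial $P$, of degree at most $D$ and with coefficients at most $e^{DM}$, such that $|P(e^z)|\le e^{-T}$ on the part of the hyperplane where $|z|\le2hs_h\Lambda_0M$. By Liouville's inequality, $P(e^z)=0$ for all $z=\sum k_jz_j$ with $0\le k_j\le hM$.

Let $\Sigma$ be the set of these points $e^z$ with all $k_j\le M$. Philippon's zero estimate \cite{Phi} gives a proper subtorus $G$ with
\[ \#(\Sigma G/G)\cdot\deg G\le C(h)D^h\le M^{h^2}. \]
The Lie algebra of $G$ is a rational subspace of height at most $\Lambda$. It contains a nontrivial combination, with coefficients at most $M$, of any $h^2+1$ of the $z_j$. Hence it contains $s_{h-1}$ independent relation vectors, contradicting the minimality of $h$.
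\end{proof}

\section{Configurations and the Euler product}\label{sec:config}

\subsection{The two inductive statements}
Let $S=(\log\Gamma)''$. We use the identities
\begin{gather}
S(w+1)=S(w)-w^{-2},\qquad q^2S(qw)=\sum_{k=0}^{q-1}S(w+k/q),\label{eq:gauss}\\
S(w)+S(1-w)=\pi^2/\sin^2\pi w,\label{eq:refl}\\
(\log\zeta)''(x)=(\log\zeta)''(1-x)+S(1-x)-\frac{\pi^2}{4\sin^2(\pi x/2)}.\label{eq:FE}
\end{gather}
Call $w$ \emph{positive} if $\Re w\succ\fB$, or if $|\Re w|\le\Lambda$ and $\Im w\succ\fB$. A point $(x,w)\in\C^n\times\C^c$ is \emph{admissible} if all $w_j$ are positive and
\[ |x_i|,|w_j|\le e^\Lambda,\qquad\Re x_i\ge-\Lambda,\qquad|x_i+x_j-1|\ge e^{-\Lambda}\quad(i\ne j). \]

\begin{Def}
A \emph{configuration} of \emph{type} $(n,c)$ is a holomorphic map $z=(x,w)$ from the unit disc to admissible points, with $|z_j-z_j(0)|\le1$, together with a nonempty standard finite set of \emph{shifts} $\beta$, $|\beta|\le\Lambda$, for each $w_j$. The coordinates of $z$ are its \emph{variables}. Its \emph{jets} are the $Z^{(k)}(x_i)$ and $S^{(k)}(w_j+\beta)$, and its \emph{forms} are the $\w[H]$ with $H$ a jet. The total number of shifts is denoted $m$.
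\end{Def}

Let $\|\cdot\|$ be the maximum over $|\tau|\le1/2$, and put $t(v)=\max(1,-\log\|v-v(0)\|)$. The \emph{scales} of a configuration are the following finitely many numbers:
\begin{itemize}
\item $t(z_j)$, $\Re x_i(0)$, and $-\log\|x_i-x_j\|$ for $i\ne j$;
\item $-\log\dist(\beta-\beta',\Z)$ for distinct shifts of one variable;
\item $t(w_j-aw_i)$, for $i\ne j$ and standard rational $a$ with $|w_j-aw_i|\le\Lambda$.
\end{itemize}
In the last item $a$ is unique if it exists, and $a>0$, because the $w_j$ are positive. A configuration is \emph{$\fA$-regular} if its scales are bounded by an element of $\fA$. We put $t_0=\max(1,\Re x_i(0))$.

\begin{Thm}\label{thm:I}
The forms of an $\fA$-regular configuration are linearly independent in $\Omega_\fA$.
\end{Thm}

\begin{Thm}\label{thm:B}
Fix shifts as above. Consider a ball of radius $\rho$ in the variables $(x,w)$ and some further \emph{free coordinates} of size at most $\Lambda$. Assume that the doubled ball consists of admissible points, and that $\rho\le e^{-t_0/\Lambda}/10$, with $t_0$ computed at the center. Then a system of polynomial equations in the coordinates and jets has at most $\Lambda$ isolated solutions in the ball.
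\end{Thm}

Both theorems are proved by lexicographic induction on the type, for all cuts and ultrafilters simultaneously. For type $(0,0)$ the first is empty and the second is B\'ezout's theorem.

We record three remarks. First, by Lemma~\ref{lem:reduce}, independence at one level implies independence at all larger levels.

Second, by \eqref{eq:lie}, independence means that the forms of order $0$ freely generate a $\bK[\partial]$-module. This property is unaffected by adding torsion forms. It is also unaffected by replacing $Z$ by $\zeta'/\zeta$ or $(\log\zeta)''$, or $S$ by its image under a nonzero differential operator with constant coefficients. The trigonometric terms in \eqref{eq:refl} and \eqref{eq:FE} contribute only torsion.

Third, a relation of order $r$ yields $k-r+1$ independent relations of order at most $k$. So for large $k$ the variables and the jets of order at most $k$ have rank less than the number $N$ of these jets. Each $N$ of them then satisfy a congruence $P\equiv0$ with $P$ of norm $1$. Conversely these finitely many congruences imply dependence. We call the polynomials $P$ \emph{witnesses}.

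\subsection{Normalization and clusters}\label{sec:normal}
Suppose that $t_0$ and all $t(z_j)$ lie in $\fA$. Group the $w_j$ into classes according to the relation $w_j\equiv aw_i+\beta$, with $a$ standard rational and $\beta$ a constant of size at most $\Lambda$. In each class choose $w$ such that every member is congruent to a positive standard integer multiple of $w$ plus a constant. By \eqref{eq:gauss}, we can rewrite the functions $S(w_j+\beta)$ \emph{exactly} in terms of rational functions and of $S$ at new arguments. Each new argument is an affine function of one variable and is congruent to $w$ plus a constant. We arrange that two such constants are congruent whenever they are congruent modulo $\Z$.

Group the new arguments, and likewise the $x_i$, into \emph{clusters} of congruent ones. Up to congruence, the clusters are the arguments of an $\fA$-regular configuration. We call it the \emph{normalization} at level $\fA$. Its triple $(n,c,m)$ is lexicographically smaller than the original one, unless the original configuration was already $\fA$-regular.

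Given a cluster and an order $r$, list each of its arguments $r+1$ times. Call these the \emph{nodes} $a_0,a_1,\dots$, and let $H_k=f[a_0,\dots,a_k]$ be the divided differences of the relevant function $f$. They are holomorphic in the variables. The jets of order at most $r$ are combinations of the $H_k$ with polynomial coefficients. The converse holds with differences of distinct arguments as denominators. Since the nodes are congruent,
\begin{equation}\label{eq:hermite}
\w[H_k]=\w[f^{(k)}(a_0)]/k!\quad\text{in }\Omega_\fA.
\end{equation}

\subsection{Minimal relations determine the curve}

\begin{Lem}\label{lem:rigid}
Consider finitely many functions $f(z_j)$ of variables with $\partial z_j\ne0$. Suppose that the forms of their jets are dependent, but become independent when the functions of any one variable are omitted. Then the closure $\bL$ of the variables and jets is stable under $\partial/\partial z_1:=(\partial z_1)^{-1}\partial$.

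Moreover, for large $k$ there is a free tuple $y(z)$ whose closure contains the variables and all jets of order at most $k$. It consists of $z_1$ and of some jets, each modified by a standard multiple of its variable. Writing $z_i\equiv\phi_i(y)$, we have
\[ J:=\det\Big(\frac{\partial}{\partial z_j}\big(z_i-\phi_i(y(z))\big)\Big)_{i,j\ge2}\not\equiv0. \]
\end{Lem}
\begin{proof}
Take a minimal set of functions with dependent forms. It involves every variable. Choose in it a function $f_1$ of $z_1$, and a relation $\rho$ of least order in $f_1$.

Let $D$ be a derivation of $\bL$ satisfying the chain rule and killing $z_1$ and all the forms. By \eqref{eq:lie}, the relation $L_D\rho$ has no larger order in $f_1$ than $\rho$. By minimality it is a multiple of $\rho$. Comparing top orders in the other functions gives $Dz_j=0$ for all $j$, so $D=0$. Hence $\dd\bL$ is spanned by the forms and $\dd z_1$. Evaluating on $\partial$ shows that $\dd z_1$ is not in the span of the forms, and also gives the first assertion.

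For large $k$, choose jets $H_a=f^{(i)}(z_{j(a)})$ whose forms are a basis of the span of the forms of order at most $k$. Put $y_a=H_a+\lambda_az_{j(a)}$. Then $\dd y_a=\w[H_a]+(H_a'+\lambda_a)\,\dd z_{j(a)}$. The determinant of $(\dd z_1,\dd y_a)$ in the basis $(\dd z_1,\w[H_a])$ is a polynomial in $\lambda$, equal to $1$ at $\lambda_a=-H'_a$. Choose a standard $\lambda$ at which it is nonzero.

Finally, a nonzero vector in the kernel of the matrix defining $J$ would give a nonzero functional on the span of the $\dd y$ that kills $\dd z_1$ and all $\w[H_a]$. This is impossible.
\end{proof}

\subsection{Descent from the largest scale}
Suppose that the largest scale $\ell$ of a configuration satisfies $\ell\succ\fB$. Put
\[ \fA=\fB\ell,\qquad\fA^-=\{a:\Lambda a\le\ell\text{ for all }\Lambda\}. \]
Call a function $v$ \emph{slow} if $t(v)\succ\fA^-$. The \emph{slow part} is the configuration formed by the slow variables. To obtain the \emph{residual configuration}, delete the slow variables and the $x_i$ with $\Re x_i(0)\succ\fA^-$, and normalize at level $\fA^-$. Its triple $(n,c,m)$ is smaller than the original one.

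\begin{Prop}\label{prop:descent}
If the forms of the slow part are independent at level $\fA$, and those of the residual configuration are independent at level $\fA^-$, then all the forms are independent at level $\fA$.
\end{Prop}
\begin{proof}
Call a form $\sum a_i\,\dd g_i$ \emph{integral} if the $a_i,g_i$ are bounded at level $\fA^-$. Write $O(\e)$ for $\e$ times an integral form or an $\fA^-$-bounded scalar. Dividing by the largest coefficient and applying Lemma~\ref{lem:reduce}, we get:
\begin{itemize}
\item[$(*)$] Let $\alpha_i$ be integral forms that are independent at level $\fA^-$, and let $\e$ be non-negligible at level $\fA$. If $\sum C_i\alpha_i=O(\e)$ in $\Omega_\fA$, then every $C_i$ is $O(\e)$.
\end{itemize}
Call a form \emph{null} if it is $O(e^{-\Lambda\ell})$ for every $\Lambda$. If $H$ is a function of slow arguments, bounded on a unit neighborhood of their values, then $\w[H]$ is null. Indeed, we may subtract from $H$ a Taylor polynomial of any degree in $\fB$.

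\emph{Rewriting a relation.}
Suppose there is a relation. For the non-slow $x_i$ with $\Re x_i(0)\succ\fA^-$, replace $Z$ by
\[ -\zeta'/\zeta=\sum_{p,\,e\ge1}p^{-ex}\log p, \]
and group these variables into \emph{Dirichlet clusters} at level $\fA^-$. Group the other non-slow arguments as in \S\ref{sec:normal}. All the arguments are distinct at level $\fA$. So the relation becomes
\begin{equation}\label{eq:rel}
\sum_{C,k}A_{C,k}\,\w[H_{C,k}]=\text{a null form},
\end{equation}
where $C$ runs over the clusters. The coefficient vectors $A_C$ are not all zero, because the slow part is independent.

By \eqref{eq:hermite}, the forms of the non-Dirichlet clusters reduce to forms of the residual configuration. So $(*)$ shows that $A_C\ne0$ for some Dirichlet cluster. From now on $C$ runs over these clusters, and $x_C$ is a member of $C$. Let $N$ be a large standard integer and put
\[ \e=\max_C|A_C|\,N^{-\Re x_C(0)}. \]
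The terms with $p^e>N$ contribute $O(\e)$ to \eqref{eq:rel}.

\emph{Separating the primes.}
Choose affine functions $u_1,\dots,u_t$ of the $x_C$, vanishing at $\tau=0$ and $\Z$-independent at level $\fA^-$, such that each $x_C-q_C\cdot u$ is slow. Here the $q_C$ are nonzero integer vectors of size at most $\Lambda$. Put $X_{ap}=p^{-u_a}$. Choose a maximal $\Z$-independent subfamily of $\{u_a\log p:p\le N\}$, called the \emph{basis}. By Lemma~\ref{lem:primes}, the omitted members involve a set $\mathcal P_0$ of primes whose size is bounded independently of $N$. The form $\eta$ of an omitted member is a rational combination of the forms $\eta$ of the basis, plus a null form.

At level $\fA^-$ the forms $\eta$ of the basis are independent by Lemma~\ref{lem:ax}. They are torsion, whereas the residual forms generate a free module. So the two families are jointly independent, and $(*)$ applies to their union.

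For a fixed prime $p$, let $L_C(e)$ be the combination, with coefficients $A_{C,k}$, of the divided differences of $p^{-ex}$ at the nodes of $C$. Each of these divided differences is $\prod_aX_{ap}^{eq_{Ca}}$ times a function of slow arguments. Let $\bL$ be the field of rational functions, of degree at most $\Lambda$, in the $A_{C,k}$, the variables, and the $X_{ap}$ with $p\in\mathcal P_0$. Functions of slow arguments can be replaced by Taylor polynomials, which lie in $\bL$, at the cost of errors $O(\e)$. Thus for $p\notin\mathcal P_0$, the coefficient of $\eta[-u_a\log p]$ gives
\begin{equation}\label{eq:coef}
\sum_C\sum_{p^e\le N}eq_{Ca}L_C(e)\in\bL+O(\e).
\end{equation}

At level $\fA^-$, the rank of the bounded elements of $\bL$ is at most the number of generators of $\bL$. This number is bounded independently of $N$. Also, the $\dd X_{ap}$ with $p\notin\mathcal P_0$ satisfy at most $t$ independent relations. So for all but a bounded number of primes $p\le N$, the differentials $\dd X_{1p},\dots,\dd X_{tp}$ are independent modulo those of the bounded elements of $\bL$. For such $p$, a sum of distinct monomials in the $X_{ap}$ with coefficients in $\bL$ is $O(\e)$ only if each term is. To see this, divide by the largest coefficient and apply the derivations $X_{ap}\,\partial/\partial X_{ap}$ in the residue field. So \eqref{eq:coef} splits into the equations
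\begin{equation}\label{eq:split}
\sum_{(C,e):\ eq_C=q}L_C(e)=O(\e)\qquad(q\ne0).
\end{equation}
Here $e$ may run over all standard positive integers, since terms with $p^e>N$ are $O(\e)$.

\emph{Choosing the prime.}
Let $Q$ be a standard common multiple of the numerators and denominators of all standard rationals $\lambda>0$ with $q_{C'}=\lambda q_C$ for some $C,C'$. For $C\ne C'$, the congruence $p^{Q(x_C-x_{C'})}\equiv1$ at level $\fA^-$ holds for at most one standard prime. Indeed, if it held for $p$ and $p'$, then $k\log p'-k'\log p\equiv0$ for some nonzero integers $k,k'$ of size at most $e^\Lambda$. This contradicts Baker's lower bound, which is a fixed negative power of $\max(2,|k|,|k'|)$ \cite[Thm.~3.1]{Baker}. We can therefore fix a prime $p$, bounded independently of $N$, for which \eqref{eq:split} holds and none of these congruences does.

\emph{The contradiction.}
The \emph{depth} of $C$ is the largest $e$ such that $|A_C|p^{-e\Re x_C(0)}$ is not $O(\e)$. The cluster defining $\e$ has depth at least $\log N/\log p-1$. We show that all depths are bounded independently of $N$.

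Fix $C$, and suppose that all clusters $C'$ with $q_C=jq_{C'}$, for a standard integer $j>1$, have depth less than $e_0$. We may take $e_0\equiv1\bmod Q$. Apply \eqref{eq:split} with $q=eq_C$ and $e=e_0+Qi$. By the choice of $Q$ and $e_0$, we get
\[ \sum_{q_{C'}=q_C}L_{C'}(e_0+Qi)=O(\e)\qquad(i=0,1,\dots). \]
The sequence belonging to $C'$ satisfies the linear recurrence with characteristic roots $p^{-Qa}$, where $a$ runs over the nodes of $C'$. Apply the product of the corresponding difference operators for all $C'\ne C$. It has bounded coefficients and annihilates those sequences.

Put $\gamma=|p^{-Qx_C}|$, and let $s$ be the total number of nodes. The operator acts on $A_C$ by a triangular matrix. Its entries are $O(\Pi)$, where
\[ \Pi=\prod_a\max(\gamma,|p^{-Qa}|)\ge\gamma^s \]
and $a$ runs over the nodes of those $C'$. By the choice of $p$, the diagonal entries are of size $\Pi$ up to bounded factors. Inverting a confluent Vandermonde matrix now gives $|A_C|p^{-e_0\Re x_C(0)}\gamma^{2s}=O(\e)$. So $C$ has depth less than $e_0+2Qs$. Induction on $|q_C|$ bounds all depths by $nQ(2s+2)$, a contradiction for large $N$.
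\end{proof}

\emph{From now on we assume Theorems~\ref{thm:I} and~\ref{thm:B} for all types smaller than $(n,c)$.}

\begin{Lem}\label{lem:far}
Theorem~\ref{thm:I} holds for configurations of any type $(n,c')$ that have a variable $x_i$ with $t(x_i)\in\fB$ and $\Re x_i(0)\succ\fB$.
\end{Lem}
\begin{proof}
Use Proposition~\ref{prop:descent} and induction on $(c',m)$. The slow part omits $x_i$. The residual configuration either has fewer than $n$ variables $x$, or again satisfies the hypothesis.
\end{proof}

\section{Continuation of relations}\label{sec:cont}

\subsection{Stirling's series}
Put $S_+(w)=S(w)$ and $S_-(w)=-S(1-w)$. These functions have the same asymptotic series, of Gevrey order $1$, on sectors containing the right and the left closed half-plane respectively. By \eqref{eq:refl},
\begin{equation}\label{eq:jump}
S_+-S_-=-4\pi^2\sum_{k\ge1}ke^{\pm2\pi ikw}\qquad(\pm\Im w>0).
\end{equation}
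For a standard integer $K\ge1$, put $P(X)=\prod_{0<|k|\le K}(X-2\pi ik)$ and
\[ F=P(\dd/\dd w)S,\qquad G_k=\frac{P}{X-2\pi ik}(\dd/\dd w)S. \]
Each has two versions, $+$ and $-$, and $G_k'=2\pi ikG_k+F$. The jump of $F$ contains only frequencies larger than $K$ in modulus. The jump of $G_k$ contains only these and the frequency $k$.

\subsection{An algebraic model of the curve}\label{sec:model}
Suppose that the level $\fA$ is itself a cut, and that Lemma~\ref{lem:rigid} applies. Fix finitely many nonzero Nash germs in $y$, including the $\phi_i$. An \emph{expression} is a polynomial, of standard degree and with bounded coefficients, in the variables, the jets, these germs, and their derivatives with respect to $z_1$ along the curve.

Fix finitely many negligible expressions. We always include those that identify the jets in use, the $x_i-x_j$ and the $\dd z_j/\dd z_1$ with Nash germs in $y$. By saturation and the proof of Lemma~\ref{lem:der}, they are all at most $e^{-B}$ on a disc of non-negligible radius, for some $B\succ\fA$. Choose $R$ and $r$ with
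\[ R\succ\fA,\qquad r\succ\cut R,\qquad B\succ\cut r,\qquad\log r\in\fA, \]
and put $b=R^4$. Each variable is given a coordinate $\xi_j$, small on the initial disc, of one of two kinds.
\begin{itemize}
\item \emph{Ordinary}: $\xi_j=(z_j-z_j(0))/\rho_j$, where $|\log\rho_j|\in\fA$. The jets are holomorphic and at most $e^{R^2}$ for $|\xi_j|<2$.
\item \emph{Stirling}: $\xi_j=r/w_j$, where $|w_j(0)|\ge B$. The functions of this variable are $F(w_j+\beta)$.
\end{itemize}
Let $\mu$ be the minimum of $|w_j|$ over the Stirling variables, with $\mu=\infty$ if there are none.

Approximate the jets on $|\xi_j|\le1$, to within $e^{-b^2}$, by truncated Taylor or Stirling series of degree $\poly(R)$. Substitute these into the minimal polynomials of the equations $z_i=\phi_i(y(z))$. This defines an algebraic curve near the initial disc. Let $\mathcal C$ be the compact Riemann surface, of degree $\poly(R)$ over this curve, on which the chosen germs become single-valued.

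Let $\Delta$ be the product of the discriminants and the nonzero coefficients of their minimal polynomials, each scaled to norm $1$. Let $\xi$ be the product of the Stirling coordinates. By \eqref{eq:H}, for suitable exponents each of the three factors of
\[ \Theta=(J\Delta^C\xi^\Lambda)\cdot(\Delta\xi^\Lambda)\cdot\xi \]
is at most $e^{R^3}$ where all $|\xi_j|<1$. On the initial disc $\Theta$ is non-negligible.

Let $\cU\subset\mathcal C$ be the component of $\{|\xi_j|<1\text{ for all }j,\ |\Theta|>e^{-b}\}$ near the initial disc. Let $D_0\subset\cU$ be a $z_1$-disc of non-negligible radius lying over the initial disc, and let $o$ be its center. Let $h$ be the harmonic measure of $D_0$ in $\cU$, extended by $1$ on $D_0$.

On $\cU$ we have $|J|,|\Delta|\ge e^{-\Lambda b}$ and $|z_j|\le e^{3b}$. This has two consequences.

\smallskip
(C1) \emph{The logarithm of the modulus of each chosen germ varies by at most $\poly(R)$ on $\cU$.} Indeed, each coefficient of its minimal polynomial stays within a factor $e^{\poly(R)}$ of its norm. So this logarithm stays within $\poly(R)$ of the set of slopes of a fixed Newton polygon. There are at most $\Lambda$ slopes, and $\cU$ is connected.

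\smallskip
(C2) Choose signs $\sigma_j$ with $\sigma_j\Re w_j\ge-1$ for the Stirling variables. By Newton's method, the equations $z_i=\phi_i(y(z))$ with the true functions $F_{\sigma_j}$ have a solution $z^\sigma$ with the same $z_1$, within $e^{-b^2/2}$ of the given point of $\cU$. On $D_0$ it agrees with the original curve to within $e^{-B/2}$. Expressions evaluated at $z^\sigma$ are holomorphic and at most $e^{\poly(R)}$ on $z_1$-discs of radius $e^{-\poly(R)}$ about the points of $\cU$. By \eqref{eq:jump}, their values for two permitted choices of $\sigma$ differ by at most $e^{-6K\mu}$.

\begin{Lem}\label{lem:max}
Let $0\le h_0<1$ and $0\le\lambda\le B/4$, and suppose that $\lambda(h-h_0)\le K\mu$ on $\cU$. Then each of the chosen negligible expressions $E$ satisfies
\[ \log|E(z^\sigma)|\le\poly(R)-\lambda(h-h_0)\quad\text{on }\cU. \]
\end{Lem}
\begin{proof}
Put $u^\sigma=\log|E(z^\sigma)|-\poly(R)\le0$ and $\varphi=-\lambda(h-h_0)$. By (C2), the functions $\max(u^\sigma,\varphi)$ for different permitted $\sigma$ differ by less than $e^{-r}$. Hence
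\[ \max_\sigma\Big(\max(u^\sigma,\varphi)+e^{-r}\sum\sigma_j\Re w_j\Big) \]
is subharmonic off $D_0$, since the maximum is never attained near the edge of the domain of $\sigma$. The added term has modulus less than $1$. On the boundary of $\{h>h_0\}\setminus D_0$ we have $u^\sigma\le\varphi$. Now apply the maximum principle.
\end{proof}

\begin{Lem}\label{lem:select}
Let $\cU'\subset\cU$ be a domain containing $o$, on which $|\xi_j|<1/2$ for all $j$ and $|\Theta|>e^{-b/2}$. The part of $\partial\cU'$ where $|\Theta|=e^{-b/2}$ has infinitesimal harmonic measure at $o$.

Let $v$ be a function of one coordinate $\xi_j$, with $0\le\nabla^2v\le10$, whose harmonic average over $\partial\cU'$ exceeds $v(o)$ by $1/\poly(R)$. Then $\cU$ contains a $\xi_j$-disc of radius $1/\poly(R)$, centered at a point of $\cU'$ where $\nabla^2v\ne0$, on which:
\begin{itemize}
\item $h\ge1/\poly(R)$;
\item the ordinary coordinates and the logarithms of the Stirling coordinates have derivatives at most $\poly(R)$;
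\item the chosen negligible expressions are negligible at level $\cut R$.
\end{itemize}
\end{Lem}
\begin{proof}
The first claim holds because $\log|\Theta|$ is subharmonic, at most $3R^3$, and at least $-R$ at $o$.

Let $G$ be the Green function of $\cU$ with pole $o$. It dominates that of $\cU'$, so Green's formula gives $\int_{\cU'}G\,\nabla^2v\ge1/\poly(R)$. By Lindel\"of's principle, the sums of $G$ over the fibers of $\xi_j$ are bounded by a Green function of the unit disc. We may therefore discard the points lying over small discs, of radius $1/\poly(R)$, about any $\poly(R)$ values of $\xi_j$. We do so for $\xi_j(o)$, for the critical values, and for the images of the zeros and poles of $\Theta$, $\xi_i$ and $\xi_i-2$.

Since $\xi_j$ has degree $\poly(R)$, we have $G\ge1/\poly(R)$ at some remaining point. By \eqref{eq:H}, a disc of radius $1/\poly(R)$ about this point lies in $\cU$, and the derivative bounds hold on it. By Harnack's inequality $G\ge1/\poly(R)$ on a disc half as large. On $\partial D_0$ we have $G\le R$, so $h\ge\min(1,G/R)$. For the last item apply Lemma~\ref{lem:max} with $\lambda=r$ and $h_0=0$.
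\end{proof}

By (C1), on this disc the $x_i-x_j$ and the $\dd z_j/\dd z_1$ are bounded and non-negligible at level $\cut R$. The same holds for any other prescribed nonzero element of the closure of $y$.

\subsection{Configurations with small scales}

\begin{Prop}\label{prop:macro}
Theorem~\ref{thm:I} holds for configurations of type $(n,c)$ whose scales are at most $\Lambda$.
\end{Prop}
\begin{proof}
We work at level $\fB$ and suppose that there is a relation. By induction every relation involves all the variables. The same is true after $S$ is replaced by $F$. So Lemma~\ref{lem:rigid} applies to the functions $Z(x_i)$ and $F(w_j+\beta)$. Let $\bL_0$ be the closure of the variables and the jets of these functions. In this proof primes on elements of $\bK$ denote $\partial/\partial z_1$.

\emph{Step 1: algebraic preparation.}
This is a form of the Kolchin--Ostrowski argument \cite{Kol}. Put $T_j=e^{2\pi i(w_j-w_j(0))}$, and let $\bL_1$ be the closure of $\bL_0$ and the $T_j$. The standard rational vectors $k$ with $\prod T_j^{k_j}\in\bL_0$ form a vector space. It decreases as $K$ grows, so we may assume that it does not depend on $K$.

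Let $a_{j\beta s}$ be the coefficient of $\w[S^{(s)}(w_j+\beta)]$ in the original relation, and put $\chi_{j\beta}(k)=\sum_sa_{j\beta s}(2\pi ik)^s$. For each $j$, some polynomial $\chi_{j\beta}$ is nonzero. By Lagrange interpolation, modulo the span of $\dd\bL_1$ the relation reads
\begin{equation}\label{eq:KO}
\sum_{j,\beta}\ \sum_{0<|k|\le K}\frac{\chi_{j\beta}(k)T_j^k}{P'(2\pi ik)}\,\dd\big(G_k(w_j+\beta)/T_j^k\big)=0.
\end{equation}
We have $(G_k/T_j^k)'=w_j'F/T_j^k\in\bL_1$. So the space of relations between these differentials is stable under differentiation, and it has a basis of constant vectors $(c_{j\beta k})$. For each basis vector, Lemma~\ref{lem:der} gives
\[ \Psi:=\sum c_{j\beta k}G_k(w_j+\beta)/T_j^k\in\bL_1. \]

We make the following construction for every variable $w_i$ with $T_i\notin\bL_0$; say $i=1$. Call $j$ \emph{matched} if $E_j:=T_1T_j^{-\lambda_j}\in\bL_0$ for some standard rational $\lambda_j$. This $\lambda_j$ is unique and nonzero, and $\lambda_1=1$. Let $k_0$ be a large standard integer, depending only on the $\lambda_j$ and on the length and order of the relation. We take $K$ much larger than $k_0$. For $1\le k\le k_0$ we claim that some $\Phi\in\bL_0$ satisfies
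\begin{equation}\label{eq:Phi}
\Phi'-2\pi ikw_1'\Phi=\sum\nolimits^*c_{j,\beta,\lambda_jk}\,E_j^kw_j'F(w_j+\beta).
\end{equation}
Here $\sum^*$ runs over the matched $j$ with $\lambda_jk\in\Z$, and over their shifts.

Indeed, the forms $\dd T_j/T_j$ are killed by differentiation modulo the span of $\dd\bL_0$. So the derivations of $\bL_1$ over $\bL_0$ have a basis of derivations $D$ for which all $DT_j/T_j$ are constant. These commute with differentiation. Two monomials in the $T_j$ have the same eigenvalues exactly when their ratio lies in $\bL_0$. Let $\Pi$ be a polynomial in these derivations that equals $1$ on the eigenvalue of $T_1^{-k}$, and vanishes on the eigenvalue $0$ and on all other eigenvalues occurring in $\Psi'$. Then $\Pi\Psi$ is an eigenvector up to constants, so $\Pi^2\Psi$ is an eigenvector. Thus $\Phi=T_1^k\Pi^2\Psi$ lies in $\bL_0$ and satisfies \eqref{eq:Phi}.

Now apply \S\ref{sec:model}, with the $x_i$ ordinary, $\rho_i=R$, and the $w_j$ Stirling. Among the germs we include all the $\Phi$ and $E_j$, and those $T_j$ that lie in $\bL_0$. Their differential equations are included among the negligible expressions. We also include the coefficients of one relation between the forms of $Z$ and $F$, and the negligible coordinates of this relation in the basis $\dd y$. If some $\lambda_jw_j-w_i$ with $j\ne i$ is congruent to a constant, we include this congruence too. By regularity the constant has modulus $\succ\fB$, and we take $B$ smaller than this modulus.

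Choose $\nu\succ\fB$ with $R\succ\cut\nu$. Let $\cU'$ be the component at $o$ of the set where
\[ |\xi_j|<\tfrac12,\quad|\Theta|>e^{-b/2},\quad|\Re x_i|<\sqrt R,\quad|w_j|<e^\nu,\quad|x_i+x_j-1|>e^{-\nu}\ \ (i\ne j). \]
The functions $-\log|w_j|$ and $\log|x_i+x_j-1|$ are subharmonic, at most $\Lambda$, and at least $-\Lambda$ at $o$. So the last two conditions account for an infinitesimal part of the harmonic measure of $\partial\cU'$. So do the conditions $|x_i-x_i(0)|<R/2$, as one sees from the harmonic function $\Re\big((x_i-x_i(0))^2\big)$, which is at most $2R$ on $\cU'$. Hence a non-infinitesimal part of the harmonic measure lies on a set $|\Re x_i|=\sqrt R$ or on a set $|w_j|=2r$.

\emph{Step 2: exit through $|\Re x_i|=\sqrt R$.}
Apply Lemma~\ref{lem:select} with $v=(|\Re x_i|-\sqrt R/2)_+^2/R^2$. Shrink the resulting disc by a factor $e^{-\nu}/\poly(R)$, so that all variables vary by less than $1/2$ on it. We work on this disc with the cut $\cut\nu$ and the level $\cut R$. We have $t(x_i)\in\cut\nu$ and $|\Re x_i|\succ\cut\nu$. The chosen relation still holds, and by (C1) it still involves the forms of $Z$.

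Replace each $x_j$ with $-\Re x_j\succ\cut\nu$ by $1-x_j$, using \eqref{eq:FE}. This adds $1-x_j$ to the arguments of $S$. Make all arguments of $S$ positive using \eqref{eq:refl}, and normalize. The result is a regular configuration, whose forms are independent by Lemma~\ref{lem:far}. These operations preserve the rank of the forms of $Z$ modulo the forms of $S$ and torsion. This contradicts the relation.

\emph{Step 3: exit through $|w_j|=2r$; finding a path.}
Lemma~\ref{lem:select}, with $v=(|\xi_j|-1/4)_+^2$, gives a point where $\mu\le4r$ and $h\ge1/\poly(R)$. Let $p_*$ maximize $h/\mu^{1/48}$ on $\cU$, and let $h_*,\mu_*$ be the values there. Then $r\le\mu_*\le r\poly(R)$ and $h_*\ge1/\poly(R)$. Number the variables so that $|w_1(p_*)|=\mu_*$. Below, $c_0,c_1$ and $C$ denote positive absolute constants.

Where $h>h_*/8$ we have $\mu\ge8^{-48}\mu_*$ and $h/h_*\le8^{48}\mu/\mu_*$. So Lemma~\ref{lem:max} applies with $h_0=h_*/8$ and $\lambda=8^{-48}K\mu_*/h_*$. It shows that on $\{h>h_*/4\}$ the chosen negligible expressions are at most $e^{-c_0K\mu_*}$.

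Let $V$ be the component at $p_*$ of $\{h>h_*/4,\ |w_1|<C\mu_*\}$. It does not meet $D_0$. We claim that $\arg w_1$ changes by $6\pi$ along some path in $V$ starting at $p_*$. Otherwise $u=\Re\big((w_1/w_1(p_*))^{1/24}\big)$ is single-valued and harmonic on $V$, with $u\ge|w_1/\mu_*|^{1/24}/\sqrt2$. On $\partial V$ we then have
\[ h\le h_*/4+\sqrt2\,C^{-1/48}h_*u. \]
For large $C$ this contradicts the maximum principle at $p_*$.

So there is a path in $V$ along which $\arg w_1$ goes from $-\pi/2$ to $3\pi/2$. By (C2) and the two-constants theorem, the bound $e^{-c_0K\mu_*}$ persists, with a smaller $c_0$, on a neighborhood of the path of width $e^{-\poly(R)}$. The domain $\cU$ is covered by $e^{\poly(R)}$ discs of that size. We may therefore assume that the length of the path, and the number of its crossings of the lines $\Re w_j=0$, are at most $e^{\poly(R)}$. Along the path we use the signs $\sigma_j=\operatorname{sign}\Re w_j$.

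Along this path $\Im w_1$ varies by at least $c_1\mu_*$. If $T_1$ were in $\bL_0$, its differential equation would contradict (C1). So Step~1 applies to $w_1$.

\emph{Step 4: adding up the jumps.}
The function $E_je^{-2\pi i(w_1-\lambda_jw_j)}$ equals a constant $A_j$ along the path, up to a relative error $e^{-c_0K\mu_*/2}$. Here $A_1=1$. Let $n_j$ be the signed number of times that $\lambda_jw_j$ crosses the positive imaginary axis, with signs given by the change of $\sigma_j$. Then $n_1=\pm1$. If there is any such crossing, then (C1), applied at the crossing, gives $|A_j|\le e^{7C\mu_*}$.

Consider
\[ \Xi=e^{-2\pi ikw_1}\Big(\Phi-\sum\nolimits^*c_{j,\beta,\lambda_jk}\,E_j^k\,G_{\lambda_jk}(w_j+\beta)\Big). \]
At both ends of the path $\Im w_1\le-c_1\mu_*$, so $\Xi$ is negligible there. By \eqref{eq:Phi}, its total variation between crossings is negligible, because $K$ is large compared with $k_0$. For the same reason, the frequencies larger than $K$ contribute negligibly to its jumps. By \eqref{eq:jump} we obtain
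\[ \sum\nolimits^*n_j|\lambda_j|\,c_{j,\beta,\lambda_jk}\,P'(2\pi i\lambda_jk)\big(A_je^{2\pi i\lambda_j\beta}\big)^k\equiv0. \]
The coefficient vector of \eqref{eq:KO} is a bounded combination of the constant vectors. We may assume that this holds on the initial disc to within $e^{-B}$, an error that the factors $A_j^k$ leave negligible. Hence on the initial disc
\begin{equation}\label{eq:stokes}
\sum\nolimits^*n_j|\lambda_j|\,\chi_{j\beta}(\lambda_jk)\big(A_jT_j^{\lambda_j}e^{2\pi i\lambda_j\beta}\big)^k\equiv0\qquad(1\le k\le k_0).
\end{equation}

Expressing the condition $\lambda_jk\in\Z$ by roots of unity, we view the left side as an exponential polynomial in $k$. Its length does not depend on $k_0$ or $K$. By regularity, the bases $T_1e^{2\pi i\beta}$ are pairwise incongruent.

They are also incongruent to every base with $j\ne1$ and $n_j\ne0$. This is clear if $\lambda_jw_j-w_1$ is not congruent to a constant. If it is, the constant has modulus at least $B$, and evaluating at a crossing shows that $A_j$ is negligible.

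Remove each base $\gamma$ with $j\ne1$ by a power of the operator $(\text{shift}-\gamma)/\max(1,|\gamma|)$. Inverting a confluent Vandermonde matrix then shows that all the $\chi_{1\beta}$ vanish. This is a contradiction.
\end{proof}

\section{Counting zeros and completing the induction}\label{sec:zeros}

\subsection{Fast configurations}
Put $t=\min_jt(z_j)$. Call an $\fA$-regular configuration \emph{fast} if $t_0/t\succ\fB$ or $\cut{dt}\subset\fA$.

\begin{Prop}\label{prop:fast}
Theorem~\ref{thm:I} holds for fast configurations of type $(n,c)$.
\end{Prop}
\begin{proof}
We use induction on $m$. Let $\ell$ be the largest scale. If $\ell\in\fB$, apply Proposition~\ref{prop:macro}. If $t_0/t\succ\fB$ or $\ell\succ\cut{dt}$, apply Proposition~\ref{prop:descent}: some variable is not slow, and the residual configuration either has smaller type, or is fast with smaller $m$. So a counterexample satisfies
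\begin{equation}\label{eq:remaining}
t\succ\fB,\qquad\ell\in\cut{dt},
\end{equation}
and its forms are dependent at level $\cut{dt}$.

Fix witnesses for such a counterexample. Choose $\rho=e^{-\Lambda}$ such that all points within $4\rho$ of $z(0)$, in each coordinate, are admissible. Apply \S\ref{sec:model} at level $\cut{dt}$, with all variables ordinary, $\rho_j=\rho/t$, and $R\le t^{\sqrt d}$. We carry along the witnesses and the functions defining the scales. Lemma~\ref{lem:select}, with $v=|\xi_j|^2$ for a suitable $j$, gives a new fast counterexample at level $\cut R$. It lies within $\rho/t$ of the old one. Its parameter is $t'\le\Lambda+d\log t$, and the witnesses are at most $e^{-t}$ on it. If $\log t\in\fB$, this contradicts \eqref{eq:remaining} for the new counterexample.

Thus every counterexample near $z(0)$ has $\log t\succ\fB$, and in particular $t\ge e^{\sqrt{t'}}$ and $t'\ge e^d$. Consider the internal family of discs, with their own parameters $t$, such that:
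\begin{itemize}
\item $t\ge e^d$, and the center is within $2\rho/t$ of the original $z(0)$;
\item the scales are at most $\exp(t^{1/4})$;
\item the witnesses are at most $\exp(-e^{\sqrt t})$.
\end{itemize}
Every member is a fast counterexample. By \eqref{eq:remaining}, the construction above produces a member from the original counterexample. From any member it produces another with $t$ at most half as large. This is impossible for a member whose $t$ is close to the infimum.
\end{proof}

\subsection{The B\'ezout bound}

\begin{Prop}\label{prop:B}
Theorem~\ref{thm:B} holds for type $(n,c)$ without free coordinates. If Theorem~\ref{thm:I} holds for type $(n,c)$, then so does Theorem~\ref{thm:B} in general.
\end{Prop}
\begin{proof}
We use induction on the number of free coordinates. By a covering argument, we may pass freely between concentric balls. Suppose there are $N_0\succ\fB$ isolated solutions. Take generic linear combinations of the equations and perturb their constant terms generically. We obtain a square system $P_1=\dots=P_q=0$ with at least $N_0$ nondegenerate solutions, such that $P_1,\dots,P_{q-1}$ define a smooth curve $X$ and have independent differentials on it.

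Choose $\nu\succ\fB$ small enough; in particular $N_0\succ\cut\nu$, and the $w_j$ remain positive for $\cut\nu$. Enlarging the ball, we may assume $\rho\ge e^{-\Lambda-t_0/\nu}$. The hypotheses of Theorem~\ref{thm:B} still hold for the cut $\cut\nu$.

Fixing one coordinate gives a system covered by the induction. So by Wirtinger's formula $X$ has area at most $\rho^2\poly(\nu)$. By Lemma~\ref{lem:W}, some Weierstrass polydisc, with radii at least $\rho/\poly(\nu)$ and degree $\poly(\nu)$, contains $N_0/\poly(\nu)$ solutions in its inner half. Rescale its base to the unit disc, with coordinate $s$. Let $Q$ be the product of $P_q$ and the Jacobian of $P_1,\dots,P_{q-1}$ in the fiber directions. Let $g(s)$ be the product of the values of $Q$ on the fiber of $X$ over $s$. It is holomorphic and not identically zero.

\emph{Step 1: a disc on which $Q$ is an exponential.}
Put $u(r)=\log\max_{|s|\le r}|g|-\log\max_{|s|\le1/2}|g|$. By Jensen's formula $u(3/4)\ge N_0/\poly(\nu)$. By Borel's growth lemma, there is $r\in[3/4,7/8]$ such that $N=u(r)$ satisfies $u(r+\delta)\le2N$, where $\delta=(\log N)^{-2}$.

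By the Poisson--Jensen formula, $g$ has at most $N\delta^{-C}$ zeros $a$ in $|s|<r+\delta/2$, and
\[ \Big|\,g'/g-\sum_a(s-a)^{-1}\Big|\le N\delta^{-C}\qquad(|s|<r+\delta/4). \]
By subharmonicity of $\log|g|$, the integral of $|g'/g|$ over the latter disc is $\gg N\delta$. The discs of radius $N^{-2/3}$ about the zeros contribute at most $N^{5/6}\delta^{-C'}$ to this integral. So $|g'/g|\gg N\delta$ at some point outside these discs.

Over the disc of radius $N^{-2/3}$ about this point, $X$ is a union of graphs on which $Q$ has no zeros. Rescale this disc to the unit disc. On one of the graphs $|(\log Q)'(0)|\ge N^{1/4}$. Apply Borel's lemma to the maximum modulus of $(\log Q)'$. We get $M_1\ge N^{1/4}$ and a subdisc of radius $(\log M_1)^{-2}$ on which $|(\log Q)'|\le2M_1$, with $|(\log Q)'|=M_1$ at the center. On a comparable disc we may use $\log Q$ as a parameter. This gives a holomorphic disc $z(\tau)$ in $X$ on which
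\[ Q=\text{const}\cdot e^{M\tau},\qquad M\ge N^{1/5}\succ\cut\nu. \]
Moreover $|s(\tau)-s(\tau')|\ge M^{-4}|\tau-\tau'|$.

\emph{Step 2: choosing the level.}
If some variable $x_i$ or $w_j$ is constant on this disc, replace its functions by Taylor polynomials of standard degree. We get a system of smaller type with $\gg M$ nondegenerate solutions, contradicting the induction. Otherwise let $\ell$ be the maximum of $t_0$, the $t(x_i)$ and the $t(w_j)$. Put
\[ \fA=\cut{\nu\log M}\ \text{ if }\ell\in\cut{\nu\log M},\qquad\fA=\fB\ell\ \text{ otherwise.} \]
Normalize at level $\fA$, with the original cut $\fB$. If there are no free coordinates, then $t\le t_0/\nu+\Lambda+5\log M$, so the normalization is fast. In both cases of the proposition, its forms are therefore independent.

\emph{Step 3: stable solutions.}
Let $H=(H_1,\dots,H_L)$ be the divided differences of all the clusters. Write $P_1,\dots,P_{q-1}$ and $Q$ as rational functions of $(z,H)$. Regard $H$ as independent coordinates. The first $q-1$ equations then define, near our disc, a smooth variety $W$ of dimension $L+1$.

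By \eqref{eq:hermite} the $L$ forms $\w[H_i]$ are independent. They vanish on $\partial$, so $(z,H)$ has rank $L+1$. By Lemma~\ref{lem:nash}, $W$ is locally the graph of a Nash map in a free subtuple $y$, and the logarithmic derivatives of $Q$ in $y$ are Nash germs. Since $\dd\log Q$ takes the value $M$ on $\partial$, the equations
\begin{equation}\label{eq:stable}
H=H(z),\qquad\log Q=\text{const}
\end{equation}
on $W$ have non-negligible Jacobian. Their second derivatives are bounded on a polydisc of non-negligible radius.

These bounds hold uniformly on a set of $\tau$ of area at least $1/\Lambda$. Some progression $\tau_0+2\pi i\Z/M$ meets this set in $M/\Lambda$ points. At these points $Q$ takes a single value, and their mutual distances are non-negligible. Hence there is $a\in\fA$ such that \eqref{eq:stable} keeps $M/\Lambda$ nondegenerate solutions when $H(z)$ is perturbed near these points by at most $e^{-a}$ in the $C^2$ norm.

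\emph{Step 4: truncation.}
In the first case of Step~2, replace all the functions by Taylor polynomials of degree in $\fA$. B\'ezout's theorem gives $M\le\poly(\nu\log M)$, a contradiction.

In the second case, some variable $z_j$ among the $x,w$ varies by at most $e^{-\ell/\nu}$ on the disc. Indeed, either $\ell=t(z_j)$ for some $j$, or $\ell=t_0$ and we use the bound on $\rho$. In every cluster containing an argument derived from $z_j$, all the nodes are then within $e^{-\ell/(2\nu)}$ of a constant. In these clusters replace the function by a Taylor polynomial of degree $\Lambda\nu$. This perturbs $H$ by at most $e^{-a}$.

Express the other divided differences through jets. After a generic perturbation of constant terms, the denominators do not vanish at the solutions, and we clear them. In the new system $z_j$ occurs only polynomially, so after a translation it is a free coordinate. The type is thus smaller, and the induction gives $M\le\poly(\nu)$. This is again a contradiction.
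\end{proof}

\subsection{End of the induction}
It remains to prove Theorem~\ref{thm:I} for an arbitrary configuration of type $(n,c)$. Let $\ell$ be its largest scale, and suppose that its forms are dependent at level $\fB\ell$. Fix witnesses and apply Lemma~\ref{lem:rigid}.

The minimal polynomials of the equations $z_i=\phi_i(y(z))$ are polynomials in the variables and jets. After an arbitrarily small generic change of their constant terms, they define a smooth curve $X$. Since $J\not\equiv0$, this curve is negligibly close to our disc over a subdisc of non-negligible radius. So the witnesses are at most $e^{-B\ell}$ on a piece of $X$, for some $B\succ\fB$.

Choose $\nu\succ\fB$ small enough, with $B\succ\cut\nu$. Consider a ball of radius $\rho=e^{-\Lambda-t_0/\nu}$ about a point of this piece. We apply Proposition~\ref{prop:B}, without free coordinates, for the cut $\cut\nu$.

As before, $X$ has a Weierstrass polydisc centered at this point, with radii at least $\rho/\poly(\nu)$. Let $s$ be its base coordinate, rescaled to the unit disc. Rotating slightly, we may assume $\partial s\not\equiv0$. Consider the following functions on $X$: the witnesses, the $x_i-x_j$, and the $s$-derivatives of the $z_j$ and of the $w_j-aw_i$ occurring in the scales. By Proposition~\ref{prop:B}, each is constant or has valency $\poly(\nu)$ on the relevant component of $X$. Their zeros and poles, together with the branch points, lie over a set $\Sigma$ of $\poly(\nu)$ values of $s$. We ignore witnesses that vanish identically.

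Choose a starting point on our piece with $\dist(s,\Sigma)\ge e^{-\Lambda\ell}/\poly(\nu)$. By averaging over directions, there is a segment of length between $1/4$ and $1/2$ from this point such that
\[ \int\frac{|\dd s|}{\dist(s,\Sigma)}\le\ell\poly(\nu), \]
and whose endpoint is at distance at least $1/\poly(\nu)$ from $\Sigma$. Lift the segment to $X$. By \eqref{eq:H}, the logarithms of the moduli of our functions change by at most $\ell\poly(\nu)$ along it.

An $s$-disc of radius $1/\poly(\nu)$ at the endpoint is therefore a regular configuration at level $\cut\nu\ell$, on which the witnesses are negligible. It has $t\le t_0/\nu+\Lambda$, so it is fast. This contradicts Proposition~\ref{prop:fast}.

Thus Theorem~\ref{thm:I} holds for type $(n,c)$. By Proposition~\ref{prop:B} so does Theorem~\ref{thm:B}, and the induction is complete.\qed

\section{Proofs of the main theorems}\label{sec:main}

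\begin{proof}[Proof of Theorem~\ref{thm:ax}]
Restrict the germs to a small disc on which no $x_i+x_j-1$ with $i\ne j$ vanishes. They form a $\fB$-regular configuration of type $(n,0)$. By Theorem~\ref{thm:I}, its $n(r+1)$ forms of order at most $r$ are independent. They vanish on $\partial$, while $\dd x_1$ does not. So the variables and the jets of order at most $r$ contain a free tuple of length $n(r+1)+1$. Such a tuple is algebraically independent over $\C$. The jets of $Z$ and of $\zeta$ generate the same field over $\C(x_1,\dots,x_n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bezout}]
If the theorem fails, then by saturation there is an infinite $d$ and a system of degree at most $d$ whose number of isolated solutions exceeds $\cut d$. Cover $E^n\times E'$ by finitely many small standard balls. Since $E\cap(1-E)=\emptyset$, their doubles consist of admissible points. This contradicts Theorem~\ref{thm:B} for type $(n,0)$.
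\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:wilkie}]
We follow the inductive scheme of \cite{BN}. Inverting coordinates preserves heights, so we may assume $A\subset[-1,1]^m$.

Consider the algebra generated by the coordinates and by all derivatives of the functions defining $\R_\zeta$. It is closed under differentiation. By Gabrielov's theorem of the complement and his fiber-cutting lemma \cite{Gab}, $A$ is a finite union of sets $\pi(Y)$ with the following properties. The set $Y$ lies in a fixed compact box, and is open in the set of nonsingular real solutions of a system $F_1=\dots=F_s=0$ from this algebra. The map $\pi$ is a coordinate projection whose restriction to $Y$ is an immersion.

The functions $\Re Z(a+ib)$ and $\Im Z(a+ib)$ are linear combinations of $Z(a+ib)$ and $Z(a-ib)$. So Theorem~\ref{thm:bezout} applies to the $F_i$ on a complex neighborhood of the box.

Put $T=g\log H$. By descending induction on $k$, we construct a variety $W_k\subset\C^m$ over $\Q$, of pure dimension $k$ and degree $\poly(T)$, that contains $A^\trans(g,H)$. We start with $W_m=\C^m$. The case $k=0$ is the theorem.

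Let $k>0$, and let $W$ be a $\Q$-irreducible component of $W_k$. It is cut out by polynomials of degree at most $\deg W$. Its singular locus lies in a proper hypersurface section over $\Q$ of degree $\poly(T)$. Let $p=\pi(y)\in A^\trans(g,H)$ be a smooth point of $W$, with $y\in Y$. Put
\[ X=\{F_1=\dots=F_s=0\}\cap\pi^{-1}(W), \]
a complex analytic set. Near $y$, the map $\pi$ embeds $X$ in $W$. If $\dim_yX=k$, then $A$ contains a real neighborhood of $p$ in $W$. This neighborhood has dimension $k$, contradicting $p\in A^\trans$.

So $y$ lies in the union $X_j$ of the $j$-dimensional components of $X$, for some $j<k$. Generic fibers of the coordinate projections $X_j\to\C^j$ consist of isolated solutions of systems of degree $\poly(T)$. By Theorem~\ref{thm:bezout} and Wirtinger's formula, $X_j$ has volume $\poly(T)$ in each of finitely many fixed balls whose halves cover the box.

Choose $j+1$ coordinates that are algebraically independent on $W$. Proposition~\ref{prop:interp} gives a nonzero integer polynomial in these coordinates, of degree $\poly(T)$, that vanishes at all such points $p$. It cuts $W$ properly. Let $W_{k-1}$ be the union of all these sections. By B\'ezout's theorem it has degree $\poly(T)$.
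\end{proof}

\section{Concluding remarks}\label{sec:concluding}

\subsection{The critical line}
The proof of Theorem~\ref{thm:wilkie} applies without change to any open set $U$ that is symmetric about the real axis and disjoint from $1-U$. An example is the half-plane $\Re s<1/2$. If both $s$ and $1-s$ are allowed, then $\Gamma$ at bounded arguments and elementary functions enter the B\'ezout problem. We have not treated this case, nor that of $\zeta$ on the whole ray $(1,\infty)$.

\subsection{Effectivity and uniformity}
The nonstandard argument gives no values for $C$ and $\kappa$. The bound of Theorem~\ref{thm:bezout} is, however, uniform in the coefficients of the equations. No Diophantine condition on the parameters of a definable set is needed.

\end{document}
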